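\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\He}{\mathbb H}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Int}{\operatorname{int}}

\title{Quasiconformal flexibility of contact three-manifolds\\
and the vertical axis of the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a quasiconformal homeomorphism of the first Heisenberg group
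which maps the vertical axis onto a horizontal line. This answers a question
of Heinonen and Semmes. We also prove that any two positive coorientable
contact structures on a closed oriented three-manifold have bi-Lipschitz
equivalent Carnot--Carath\'eodory metrics. In particular, tightness is not a
bi-Lipschitz invariant.

Small dilatation excludes such behavior on the CR three-sphere. Using the
Bergman barycentric extension, we show that every quasiconformal map of the
sphere with dilatation close to one is a uniform limit of smooth
contactomorphisms. Our example is not such a limit, and therefore cannot be
factored into maps of small dilatation.
\end{abstract}

\section{Introduction}

A contact structure determines a Carnot--Carath\'eodory metric, up to local
bi-Lipschitz equivalence, and hence a class of quasiconformal maps. By
Pansu's theorem \cite{Pansu89}, these maps respect the contact structure
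almost everywhere. This leaves open whether they also obey the global
restrictions which contact topology imposes on smooth contactomorphisms.

Let
\[
 \He=\C\times\R,\qquad \xi=\ker(dt+r^2d\varphi),\qquad Z=\{0\}\times\R
\]
be the first Heisenberg group, its contact structure and its vertical axis.
Here \((r,\varphi)\) are polar coordinates on \(\C\). For the
Carnot--Carath\'eodory distance \(d\), the axis has Hausdorff dimension two.
Heinonen and Semmes asked whether a quasiconformal self-map of \(\He\) can
take \(Z\) to a locally rectifiable curve \cite[Question~25]{HS}. Balogh
\cite{Balogh} showed that the dimension of suitable Cantor sets can be changed
at will. For curves there is an obstruction: Dimitroglou Rizell and Sullivan
\cite{DRS} proved that, in dimension three, a homeomorphism which is a limit
of contactomorphisms cannot take a Legendrian knot to a transverse one. In
higher dimensions such limits can take isotropic curves to transverse curves,
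by work of Stoki\'c \cite{Stokic}.

Our first result answers the question affirmatively.

\begin{theorem}[The vertical axis]\label{thm-axis}
There is a quasiconformal homeomorphism \(f:\He\to\He\) which maps \(Z\) onto
a horizontal line. Moreover, for some \(C\ge1\),
\begin{equation}\label{eq-square}
 C^{-1}d(a,z)^2\le d(f(a),f(z))\le C\,d(a,z)^2,
 \qquad a\in\He,\ z\in Z.
\end{equation}
\end{theorem}

The second result concerns the problem of recovering a distribution from its
metric; compare \cite[Question~1]{Pansu16}.

\begin{theorem}[Bi-Lipschitz flexibility]\label{thm-flex}
Let \(\xi_0,\xi_1\) be positive coorientable contact structures on a closed
connected oriented three-manifold \(M\). Then \((M,\xi_0)\) and \((M,\xi_1)\),
with any Carnot--Carath\'eodory metrics, are bi-Lipschitz homeomorphic.
\end{theorem}

For example, the standard tight sphere is bi-Lipschitz equivalent to every
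overtwisted sphere.

Both theorems come from one construction. A certain tight solid torus has a
contact symmetry of order four near its boundary. We extend this symmetry to a
bi-Lipschitz map of the solid torus. To do so, we fold the solid torus into a
long thin copy of itself, extend the symmetry over the region between the two
copies, and repeat. The distortion of one folding is bounded independently of
its fineness, and a normalization before each folding prevents the distortion
from accumulating.

The method has parallels in the paper of Kalaj, Gjokaj and Ja\'cimovi\'c
\cite{KGJ}. They obtain flexible boundary maps as contact lifts of
area-preserving maps, and they obtain uniform estimates by normalizing at
every point and scale. We use a lift of this kind to spread out the folded
torus. Their barycentric extension, which is modelled on that of Douady and
Earle \cite{DE}, gives the following complementary result.

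\begin{theorem}[Approximation under small dilatation]\label{thm-small}
There is \(K_*>1\) such that every \(K_*\)-quasiconformal homeomorphism of the
CR sphere \(S^3\) is a uniform limit of smooth contactomorphisms.
\end{theorem}

\begin{corollary}[Failure of approximation and factorization]\label{cor-factor}
There is a quasiconformal homeomorphism of the CR sphere \(S^3\) which is
neither a uniform limit of smooth contactomorphisms nor a finite composition
of \(K_*\)-quasiconformal homeomorphisms.
\end{corollary}

Non-factorable maps of certain closed Riemannian manifolds of dimension at
least five were found by McMillan \cite{McMillan}. Some general features of
our construction are also borrowed. Shrinking nested solid tori goes back to
Bing \cite{Bing}, and its metric use to Semmes \cite{Semmes}. Extending a map
of bounded displacement by the identity is a device of Sullivan
\cite{Sullivan}.

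Section~2 states the results we quote and introduces the model tube.
Section~3 constructs the bi-Lipschitz extension and deduces
Theorems~\ref{thm-axis} and~\ref{thm-flex}. Section~4 proves
Theorem~\ref{thm-small} and Corollary~\ref{cor-factor}.

\section{Preliminaries and the model tube}

\subsection{Conventions and quoted results}

Contactomorphisms are smooth and may reverse the coorientation. A
homeomorphism \(f\) is quasiconformal if
\[
 H_f(a)=\limsup_{r\to0}
 \frac{\sup\{d(f(a),f(b)):d(a,b)\le r\}}
      {\inf\{d(f(a),f(b)):d(a,b)\ge r\}}
\]
is a bounded function of \(a\). It is \(K\)-quasiconformal if moreover
\(H_f\le K\) almost everywhere. Quasiconformal maps of \(\He\) extend
quasiconformally to \(S^3=\He\cup\{\infty\}\) \cite{KR}.

We freely use Gray's stability theorem, the cutting off of contact
Hamiltonians, and the contact isotopy extension theorem
\cite[Chapter~2]{Geiges}.

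A transverse knot has a neighborhood \(\{r<r_0\}\times\R/\Z\) with contact
form \(dt+r^2d\varphi\). A \emph{Lutz twist} replaces this form by
\(h_1(r)dt+h_2(r)d\varphi\). Here \((h_1,h_2)\) never vanishes, equals
\((-1,-r^2)\) near \(0\) and \((1,r^2)\) near \(r_0\), and its argument
increases with positive derivative for \(r>0\), from \(-\pi\) to
\(\arctan r_0^2\). We quote three results.

\begin{enumerate}[label=(F\arabic*)]
\item On a closed connected oriented three-manifold, finitely many Lutz twists
take a given positive cooriented contact structure into any prescribed
homotopy class of cooriented plane fields \cite[Section~4.3]{Geiges}. A Lutz
twist produces an overtwisted structure. Positive overtwisted structures which
are homotopic as plane fields are isotopic \cite{Eliashberg}.

\item Let \(f_j:S^3\to S^3\) be \(K_j\)-quasiconformal, with \(K_j\to1\). A
subsequence converges either pointwise, off one point, to a constant, or
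uniformly to the boundary map of a holomorphic or anti-holomorphic
automorphism of \(\B^2\). This combines compactness \cite{KR} with Liouville's
theorem \cite{Capogna}.

\item Suppose that contactomorphisms of \(S^3\) converge uniformly to a
homeomorphism \(f\). If \(L\) is a Legendrian knot and \(f(L)\) is a smooth
knot, then \(f(L)\) is Legendrian \cite{DRS}.
\end{enumerate}

None of (F1)--(F3) is needed for Theorem~\ref{thm-axis}.

\subsection{The tube and its quarter turn}

On \(\R^3\), with coordinates \((p,q,x)\), put
\[
 \alpha=\cos x\,dp+\sin x\,dq,\qquad
 E_1=\partial_x,\qquad E_2=-\sin x\,\partial_p+\cos x\,\partial_q.
\]
Then \(E_1,E_2\) span \(\ker\alpha\), and \(d\alpha(E_1,E_2)=1\). The contact
vector field with Hamiltonian \(H\) is
\begin{equation}\label{eq-field}
 X_H=H(\cos x\,\partial_p+\sin x\,\partial_q)+(E_1H)E_2-(E_2H)E_1.
\end{equation}
Translations and periods refer to the variable \(p\). A map is
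\(\ell\)-periodic if it commutes with translation by \(\ell\). Let
\[
 U=\{|x|<\pi\},\qquad \Sigma=\{q=0,\ |x|\le\pi/2\}.
\]
A planar diffeomorphism \((p,q)\mapsto(Q(p),\lambda q)\), with
\(Q',\lambda>0\), lifts to the contactomorphism
\[
 (p,q,x)\longmapsto
 \Bigl(Q(p),\ \lambda q,\
 \arg\Bigl(\frac{\cos x}{Q'(p)}+i\frac{\sin x}{\lambda}\Bigr)\Bigr)
\]
of \(U\), which preserves \(\Sigma\). We write \(\widehat Q\), \(D_\lambda\)
and \(W^t\) for the lifts of \((Q(p),q)\), \((\lambda p,\lambda q)\) and
\((p,e^{-t}q)\). The flow \(W^t\) commutes with all these lifts. Its generator
is \(W=-q\partial_q+\sin x\cos x\,\partial_x\).

\begin{lemma}[Coordinates off the strip]\label{lem-model}
There are coordinates \((\tilde p,\tilde r,\omega)\in\R^2\times\R/4\pi\Z\) on
\(U\setminus\Sigma\) in which \(\partial_p=\partial_{\tilde p}\),
\(W=\partial_{\tilde r}\), and \(\alpha\) is a positive multiple of
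\(\cos\omega\,d\tilde p+\sin\omega\,d\tilde r\).
\end{lemma}

\begin{proof}
In the \((q,x)\)-plane, round the corners of the rectangle
\([-1,1]\times[-3\pi/4,3\pi/4]\). Every orbit of \(W\) in
\(U\setminus\Sigma\) crosses its boundary circle once, transversely. Let
\(\zeta\) be the crossing point and \(r\) the flow time from it. In the
coordinates \((p,r,\zeta)\), the form \(\alpha\) is a positive multiple of
\[
 \cos\omega(\zeta)\,dp+\sin\omega(\zeta)\,dr+\mu,
\]
where \(\mu\) is a one-form on the circle. The contact condition says that
\(\omega'\ne0\). The function \(\alpha(\partial_p)=\cos x\) has exactly four
zeros on the circle. Hence \(\omega\) identifies the circle with
\(\R/4\pi\Z\). Write \(\mu=k(\omega)d\omega\), and put
\(\tilde p=p+k\sin\omega\) and \(\tilde r=r-k\cos\omega\).
\end{proof}

\begin{definition}
The \emph{quarter turn} of \(U\setminus\Sigma\) and the \emph{tubes} around
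\(\Sigma\) are
\[
 \sigma(\tilde p,\tilde r,\omega)=(\tilde p,\tilde r,\omega+\pi),
 \qquad V_t=\Sigma\cup\{\tilde r\ge t\}.
\]
\end{definition}

Each \(V_t\) is the product of the \(p\)-axis with a closed disk, and \(V_t\)
decreases to \(\Sigma\) as \(t\to\infty\). The contactomorphism \(\sigma\)
reverses the coorientation, preserves each \(V_t\setminus\Sigma\), and
commutes with translations and with \(W^t\).

\subsection{Invariant contact structures}

Let \(S\) be a surface. A translation-invariant one-form on \(S\times\R\) is
\(a\,ds+\mu\), where \(a\) is a function and \(\mu\) a one-form on \(S\). It
is contact exactly when
\begin{equation}\label{eq-invariant}
 a\,d\mu+\mu\wedge da\ne0.
\end{equation}
We call \(\{a\le0\}\subset S\) its \emph{negative region}. The next
observation is due to Lutz \cite{Lutz}.

\begin{lemma}[Equal negative regions]\label{lem-lutz}
Two invariant cooriented contact structures with the same orientation and the
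same negative region are joined by a canonical path of invariant contact
structures. The path is constant wherever they agree.
\end{lemma}

\begin{proof}
By \eqref{eq-invariant}, the functions \(a_0,a_1\) vanish transversely. Their
quotient is therefore smooth and positive, and after rescaling one form we
have \(a_0=a_1\). Since the left side of \eqref{eq-invariant} is linear in
\(\mu\), all convex combinations of the two forms are contact.
\end{proof}

The Gray vector field of this path is invariant under translations. It is also
invariant under any map \((b,s)\mapsto(\delta(b),\lambda s)\), \(\lambda>0\),
which preserves both cooriented structures.

\section{Proofs of the main results}

\subsection{Folding the tube}

For a contact map \(\iota\), its \emph{horizontal matrix} is the matrix of
\(d\iota|_{\ker\alpha}\) in the frame \(E_1,E_2\). Norms and gradients are
Euclidean.

\begin{proposition}[Folding with bounded distortion]\label{prop-fold}
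After adding a constant to \(\tilde r\), there is \(C_0\) with the following
property. For all \(\varepsilon>0\) and \(t_1\), there are \(\ell\ge1\) and
\(\lambda>0\) with \(\lambda\ell\le\varepsilon\), and a contact embedding
\(\iota:V_0\to\Int V_{t_1}\), such that:
\begin{enumerate}[label=(\roman*)]
\item \(\|d\iota\|\le\varepsilon\), and the horizontal matrix \(A\) of
\(\iota\) satisfies
\[
 \|A^{-1}\|\,(\|A\|+\|\nabla A\|)\le C_0;
\]
\item for every sufficiently large \(t\) there is a
\(\lambda\ell\)-periodic contactomorphism \(\beta\) of \(U\), supported in
\(V_{t_1}\), with \(\iota=\beta\circ D_\lambda\circ W^t\) on \(V_0\).
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: charts.}
In the target use the coordinates
\[
 x,\qquad u=p\cos x+q\sin x,\qquad u'=-p\sin x+q\cos x.
\]
Then \(\alpha=du-u'dx\), \(E_1=\partial_x+u'\partial_u-u\partial_{u'}\) and
\(E_2=\partial_{u'}\). For a function \(F(s,r,x)\), the map
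\((s,r,x)\mapsto(x,F,F_x)\) pulls \(\alpha\) back to \(F_sds+F_rdr\). Suppose
that \(\vartheta=\arg(F_s+iF_r)\) can replace \(x\) as a coordinate. Then
\[
 (s,r,\vartheta)\longmapsto(x,F,F_x)
\]
is a contact immersion, where \((s,r,\vartheta)\) play the role of
\((p,q,x)\) in the source. We call it the chart of \(F\).

Let \(c:\R\to\C\) be a smooth embedded curve, invariant under a horizontal
translation, with tangent angle \(\gamma\). Put
\begin{equation}\label{eq-curve}
 F=\langle c(s)+ir\,c'(s),e^{ix}\rangle,
\end{equation}
using the real scalar product. The chart of \(F\) is the lift of a tubular
neighborhood map of \(c\). It is thus an embedding near \(\Sigma\), and it
maps \(\Sigma\) onto \(\{(c(s),x):|x-\gamma(s)|\le\pi/2\}\).

\medskip
\emph{Step 2: a serpentine curve.}
For \(k\in\Z\) put \(\kappa=(-1)^k\) and \(c_k=\frac32k+2i\kappa\). Consider
the unit circles centered at the \(c_k\). Let \(c\) pass clockwise over the
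upper circles and counterclockwise under the lower ones, following common
tangents in between. On these tangents
\[
 |\gamma|=\arctan\tfrac83+\arcsin\tfrac4{\sqrt{73}}
 \in\bigl(\tfrac\pi2+\tfrac1{10},\tfrac{2\pi}3\bigr).
\]
Put \(\epsilon_0=1/100\). Smooth the junctions so that \(|\gamma|<2\pi/3\)
everywhere, and so that \(\{|\gamma|\le\pi/2+3\epsilon_0\}\) still consists of
one arc of each circle. Parametrize \(c\) by arclength, with
\(c(s+\ell_0)=c(s)+3\).

Decreasing the radii to \(1/2\) turns \(c\) into a graph, which can then be
flattened. Thus \(c\) is isotopic to the real axis through periodic embedded
curves with \(|\gamma|<2\pi/3\).

On the \(k\)-th arc we have \(\gamma'=-\kappa\), and \eqref{eq-curve} reads
\(F=\langle c_k,e^{ix}\rangle+(\kappa+r)\sin(x-\gamma)\).

\medskip
\emph{Step 3: lengthening the arcs.}
For \(N\ge0\) choose an odd diffeomorphism \(X:\R\to\R\) such that
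\(X(\phi)=\phi-N\) for \(\phi\ge N+\epsilon_0\), and such that each derivative
of \(X\) is bounded independently of \(N\). For instance, let \(X'\) pass,
with a fixed profile on \([N+\epsilon_0/2,N+\epsilon_0]\), from a suitable
constant in \((0,1]\) to \(1\). Then \(X\) depends smoothly on \(N\) and is
the identity for \(N=0\). Write \(\phi=\phi(x)\) for its inverse.

Lengthen the parameter interval of each arc by \(2N\), so that \(\gamma\),
still with derivative \(-\kappa\), runs through
\(|\gamma|\le N+\pi/2+3\epsilon_0\). On this interval put
\begin{equation}\label{eq-row}
 F=\langle c_k,e^{ix}\rangle+(\kappa+r)\sin(\phi(x)-\gamma).
\end{equation}
Between the arcs keep the old \(F\), with \(s\) shifted, and replace
\(\gamma\) by \(\gamma\pm N\) according to its sign. Put
\(\theta=\phi-\gamma\), and consider the region
\begin{equation}\label{eq-region}
 |r|\le\eta,\qquad |\theta|\le\pi/2+\eta,
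\end{equation}
where \(\eta\le\epsilon_0\) is small and depends only on \(c\). Near the ends
of an arc, and between the arcs, we have \(|x|\ge\epsilon_0\) in this region.
There \(\phi=x\pm N\), so the formulas fit together smoothly. Everywhere
\begin{equation}\label{eq-theta}
 F_s+iF_r=(1-r\gamma')\cos\theta+i\sin\theta.
\end{equation}
So the chart of \(F\) is defined on \eqref{eq-region}, which contains a tube
independent of \(N\). We normalize \(\tilde r\) so that this tube is \(V_0\).
The chart conjugates translation by \(\ell=\ell_0+4N\) to translation by
\(3\). Its image lies in \(\{|x|<5\pi/4\}\).

We claim that the chart is injective. Over \(|x|\ge\epsilon_0\) it is a
reparametrization of the old chart. A point with \(|x|\le\epsilon_0\) comes
from one of the arcs. With \(R=1+\kappa r\), its coordinates \(u\) and
\(q=u\sin x+u'\cos x\) are
\begin{align*}
 u&=\tfrac32k\cos x+\kappa(2\sin x+R\sin\theta),\\
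 q&=\kappa\bigl(2+R\sin x\sin\theta+R\phi'(x)\cos x\cos\theta\bigr).
\end{align*}
Suppose that \((k_1,R_1,\theta_1)\) and \((k_2,R_2,\theta_2)\) give the same
point. If \(k_1-k_2\) is odd, equality of the values of \(q\) forces
\(R_1\cos\theta_1+R_2\cos\theta_2<0\). By \eqref{eq-region}, both cosines then
have absolute value at most \(2\eta\). Equality of the values of \(u\) now
puts \(\frac32(k_1-k_2)\cos x\) within \(1/10\) of \(\{0,\pm2\}\), which is
impossible. If \(k_1-k_2\) is even and nonzero, the values of \(u\) differ by
at least \(3\cos x-2(1+\eta)>0\). If \(k_1=k_2\), then \(u\) and \(q\)
determine \(Re^{i\theta}\). This proves the claim.

\medskip
\emph{Step 4: spreading along the strip.}
Let \(\delta>0\), and let \(\Theta\) be an increasing smooth embedding of
\([-5\pi/4,5\pi/4]\) into itself which fixes \(\pm\pi/2\). The map
\[
 (x,u)\longmapsto\Bigl(\Theta(x),\ \delta\,\frac{\cos\Theta(x)}{\cos x}\,u\Bigr)
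\]
is a smooth embedding. Its action on one-jets of graphs is a contact embedding
\(\mathcal R_{\Theta,\delta}\). Translation by \(b\) is
\(u\mapsto u+b\cos x\), so \(\mathcal R_{\Theta,\delta}\) conjugates it to
translation by \(\delta b\). For \(\delta=1\) and \(|x|<\pi/2\), this is the
contact lift of an area-preserving map of the \((q,\tan x)\)-plane.

Let \(N\) be large, and put \(N'=N+\pi/2\). In this step all implied constants
are independent of \(N\). For \(|\phi|\le N+5\pi/4\) define
\[
 m(\phi)=\Bigl(1+\frac{(N'^2-\phi^2)^2}{N'^2}\Bigr)^{1/2},\qquad
 Y(\phi)=\delta\int_0^\phi m,\qquad
 \rho=\frac{\cos Y}{\delta\cos X},
\]
where \(\delta\) is determined by \(Y(N')=\pi/2\). With \(b=N'-|\phi|\), we
have \(m\asymp1+|b|\), and the derivatives of \(m\) of positive order are
bounded. Thus \(\delta\asymp N^{-2}\) and \(|Y|\le\pi/2+O(\delta)\). Moreover
\begin{equation}\label{eq-rho}
 \rho\asymp m^2,\qquad |\rho^{(j)}|\le C_jm^2.
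\end{equation}
Indeed, for \(b\ge3\) we have \(\cos X\asymp1\) and
\(\cos Y\asymp\delta b^2\), and the derivatives of \(\delta^{-1}\cos Y\) are
\(O(m)\). For \(b\le3\), the functions \(\delta^{-1}\cos Y\) and \(\cos X\)
have bounded derivatives, and each is \(b\) times a function comparable to
one.

Let \(\iota\) be the chart of Step~3 followed by
\(\mathcal R_{\Theta,\delta}\), with \(\Theta=Y\circ X^{-1}\). It is an
embedding. It is also the chart of \(\delta^2\rho F\), regarded as a function
of \((s,r,Y)\).

To estimate \(\iota\) at a point, we may assume \(0\le s\le\ell\), by
periodicity. Then \(F\) and its derivatives with respect to \((s,r,\phi)\) are
bounded, by \eqref{eq-row} and the choice of \(X\). Let \(\phi_0\) be the
value of \(\phi\) at the point, and put \(h=\delta m(\phi_0)=O(1/N)\). We have
\(\iota=S_h\circ\tilde\iota\), where
\[
 S_h(x,u,u')=(Y(\phi_0)+hx,\ h^2u,\ hu')
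\]
and \(\tilde\iota\) is the chart of \(m(\phi_0)^{-2}\rho F\) with respect to
the variable \((Y-Y(\phi_0))/h\).

By \eqref{eq-theta} and \eqref{eq-rho}, the value and the derivatives of
\(\tilde\iota\) at the point are bounded. The determinant of its horizontal
matrix is the factor in \(\tilde\iota^*\alpha\), namely
\(m(\phi_0)^{-2}\rho\,|F_s+iF_r|\asymp1\). Finally,
\[
 dS_h(E_1)=h\bigl(E_1+(h^2-1)uE_2\bigr),\qquad dS_h(E_2)=hE_2.
\]
Hence \(\|A\|+\|\nabla A\|=O(h)\), \(\|A^{-1}\|=O(1/h)\) and
\(\|d\iota\|=O(h)\). The image lies within \(O(1/N)\) of \(\Sigma\). With
\(\lambda=3\delta/\ell\) and \(N\) large, everything except (ii) follows.

\medskip
\emph{Step 5: the isotopy.}
Deform \((\Theta,\delta)\) linearly to \((\Id,1)\), decrease \(N\) to zero,
and deform \(c\) to the real axis as in Step~2. This is an isotopy of contact
embeddings of a small tube into \(\{|x|<5\pi/4\}\). Compose on both sides with
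dilations so that the periods remain \(\ell\) and \(\lambda\ell\). The isotopy
then joins \(\iota\) to \(D_\lambda\).

Now compose with \(\mathcal R_{\Theta_0,1}\), where \(\Theta_0\) is the
identity on \([-3\pi/4,3\pi/4]\) and has image in \((-\pi,\pi)\). The isotopy
then takes place in \(U\), and its ends are unchanged. Precomposition with the
flow of \(W\) makes it defined on \(V_0\). Postcomposition with that flow
moves it into \(\Int V_{t_1}\). Since the tubes are forward invariant, we
obtain for all large \(t\) a periodic isotopy from \(D_\lambda W^t\) to
\(\iota\) through contact embeddings \(V_0\to\Int V_{t_1}\). Isotopy extension
in the quotient by the period gives (ii).
\end{proof}

\subsection{Normalization along the strip}

For a metric \(g\) on \(\ker\alpha\), let \(G\) be its Gram matrix in the
frame \(E_1,E_2\). Fix \(K=30C_0^2\).

\begin{definition}
A smooth metric \(g\) on \(\ker\alpha|_{V_0}\) is \emph{admissible} if it has
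a specified period \(\ell_g\ge1\) and
\[
 \|G^{-1}\|\,(\|G\|+\|\nabla G\|)\le K.
\]
\end{definition}

We call a function constructed from \(g\) \emph{controlled} if it and each of
its derivatives have a bound independent of the admissible metric \(g\). A
diffeomorphism \(\beta\) is controlled if \(\beta-\Id\) and \(\beta^{-1}-\Id\)
are. A controlled Hamiltonian, cut off to a fixed tube, has a controlled
time-one map.

\begin{lemma}[Normalization]\label{lem-normal}
For every admissible \(g\) there is a contactomorphism
\(\chi=\beta_0\circ\widehat P\) of \(U\) with the following properties. The
map \(\beta_0\) is controlled, \(\ell_g\)-periodic and supported in \(V_1\).
The function \(\log P'\) is controlled, and \(P(p+\ell')=P(p)+\ell_g\) for
some \(\ell'>0\). The Gram matrix of \(\chi^*g\) has condition number at most
\(2\) on \(\Sigma\).
\end{lemma}

\begin{proof}
The matrix \(G/\sqrt{\det G}\) is uniformly bounded and uniformly Lipschitz.
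Mollification at a fixed small scale gives a controlled periodic metric on
\(V_1\), which differs from a multiple of \(g\) by a factor at most \(1.1\).
This comparison is preserved by pullback, so we work with the mollified
metric. We pull it back three times. At each stage put
\[
 a=\frac{G_{11}}{\sqrt{\det G}},\qquad c=\frac{G_{12}}{G_{11}}.
\]
It suffices to achieve \(a=1\) and \(|c|\le1/10\) on \(\Sigma\).

\emph{First pullback.} Use the Hamiltonian \(\frac12b\cos^2x\), where
\(b=-G_{12}/G_{22}\), cut off away from \(\Sigma\). It vanishes to second
order on \(\partial\Sigma\). By \eqref{eq-field}, its time-one map fixes
\(\partial\Sigma\) pointwise and acts there by \(E_1\mapsto E_1+bE_2\),
\(E_2\mapsto E_2\). After pullback, \(c=0\) on \(\partial\Sigma\).

\emph{Second pullback.} Suppose that a contactomorphism restricts on
\(\Sigma\) to \((p,x)\mapsto(P(p),\Theta(p,x))\). It multiplies \(E_1\) by
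\(\Theta_x\). Since \(\alpha|_\Sigma=\cos x\,dp\), its horizontal determinant
is \(P'\cos\Theta/\cos x\). Thus the pullback has \(a=1\) on \(\Sigma\) if
\begin{equation}\label{eq-normal}
 \sqrt{\frac{a(P,\Theta)}{\cos\Theta}}\;\Theta_x=\sqrt{\frac{P'}{\cos x}}.
\end{equation}
Put
\[
 I(p,x)=\int_{-\pi/2}^x\sqrt{\frac{a(p,y)}{\cos y}}\,dy,\qquad
 I_0(x)=\int_{-\pi/2}^x\frac{dy}{\sqrt{\cos y}}.
\]
We solve \eqref{eq-normal} by defining \(P\) and \(\Theta\) through
\[
 \sqrt{P'}=\frac{I(P,\pi/2)}{I_0(\pi/2)},\quad P(0)=0,\qquad
 I(P,\Theta)=\sqrt{P'}\,I_0(x).
\]
The equation for \(P\) is autonomous, with periodic controlled right side
bounded away from zero. This gives the assertions about \(P\).

Near \(x=-\pi/2\), the functions \(I^2\) and \(I_0^2\) are smooth and
controlled, with \(x\)-derivatives bounded away from zero. Near \(\pi/2\), the
same holds for the squares of the integrals taken from \(\pi/2\). Hence
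\(\Theta\) and \(\log\Theta_x\) are controlled up to the boundary.

On \(\Sigma\) we can therefore write \((P,\Theta)=\widehat P\circ k\), where
\(k\) is a controlled diffeomorphism preserving \(p\). The linear isotopy from
the identity to \(k\) is generated by a controlled field
\(v_\tau\partial_x\) which vanishes on \(\partial\Sigma\). The quotient
\(v_\tau/\cos x\) is controlled, and we extend it with bounds to slightly
larger \(|x|\). By \eqref{eq-field}, the Hamiltonian \(-q\,v_\tau/\cos x\)
induces this isotopy on \(\Sigma\). So \((P,\Theta)\) is realized by a
contactomorphism. Along \(\partial\Sigma\) it preserves the directions of
\(E_1\) and of \(E_2=\pm\partial_p\). After pullback, \(a=1\) on \(\Sigma\),
and still \(c=0\) on \(\partial\Sigma\).

\emph{Third pullback.} Now \(|c|\le C\cos x\) on \(\Sigma\). The time-one map
of \(\frac12q^2c/(\cos^2x+\eta)\) fixes \(\Sigma\) pointwise. There it fixes
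\(E_1\) and sends \(E_2\) to
\(E_2-c\cos^2x\,(\cos^2x+\eta)^{-1}E_1\). It leaves \(a\) unchanged, and
replaces \(c\) by
\[
 \frac{c\,\eta}{\cos^2x+\eta}=O(\sqrt\eta).
\]
A fixed small \(\eta>0\) gives \(|c|\le1/10\).

Cut off the last two Hamiltonians to a fixed tube so small that
\(\widehat P\) maps it into \(V_1\). Conjugating their time-one maps by
\(\widehat P\) puts the composition in the form
\(\beta_0\circ\widehat P\).
\end{proof}

The map \(\widehat P\) need not commute with \(\sigma\). The next lemma
corrects this.

\begin{lemma}[Interpolation of quarter turns]\label{lem-interpolate}
Let \(\log Q'\) be controlled and periodic. There are a uniform constant \(T\)
and a contactomorphism \(\sigma'\) of \(U\setminus\Sigma\), with the same
period, such that
\[
 \sigma'=\sigma\ \text{ on }V_{-1}\setminus\Sigma,\qquad
 \sigma'=\widehat Q^{-1}\sigma\widehat Q\ \text{ outside }V_{-T}.
\]
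It is controlled in the coordinates of Lemma~\ref{lem-model}.
\end{lemma}

\begin{proof}
Put \(Q_\tau=(1-\tau)\Id+\tau Q\) and
\(\sigma_\tau=\widehat Q_\tau^{-1}\sigma\widehat Q_\tau\). Write
\(\sigma_\tau(p,q,x)=(p_1,q_1,x_1)\). Since \(\sigma\) commutes with
translations, \(\int_p^{p_1}Q_\tau'\) is a fixed smooth function of
\((q,x,Q'_\tau(p))\). Likewise \((q_1,x_1)\) is a fixed smooth function of
\((q,x,Q'_\tau(p),Q'_\tau(p_1))\). Hence \(\sigma_\tau\) is controlled,
jointly in \(\tau\), on \(\{0\le\tilde r\le1\}\). It commutes with \(W^t\), so
these bounds hold everywhere.

Multiply the Hamiltonian of the isotopy \(\sigma_\tau\sigma^{-1}\) by a
function of \(\tilde r\) equal to \(0\) for \(\tilde r\ge-1\) and to \(1\) for
\(\tilde r\le-2\). Let \(k\) be the resulting time-one map. The original
isotopy has bounded speed, so \(k=\sigma_1\sigma^{-1}\) outside a fixed tube.
Take \(\sigma'=k\sigma\).
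\end{proof}

\subsection{Extension of the quarter turn}

\begin{proposition}[Inductive step]\label{prop-step}
There is \(C_1\) with the following property. For every admissible \(g\) there
are a contactomorphism \(\psi\) of \(U\) and an \(\ell_g\)-periodic
contactomorphism \(\sigma_g\) of \(U\setminus\psi(\Sigma)\) such that:
\begin{enumerate}[label=(\roman*)]
\item \(\psi(V_0)\subset V_1\), and \(\|d\psi\|\le1/2\) on \(V_0\);
\item \(\psi^*g\) is admissible, and \(\psi\) conjugates translation by its
period to translation by \(\ell_g\);
\item \(\sigma_g=\sigma\) outside \(V_1\), and
\(\sigma_g=\psi\sigma\psi^{-1}\) on \(\psi(V_{-1}\setminus\Sigma)\);
\item on \(V_0\setminus\psi(V_0)\), the displacements and the differentials of
\(\sigma_g^{\pm1}\) are bounded by \(C_1\).
\end{enumerate}
\end{proposition}

\begin{proof}
Take \(\chi\) and \(\ell'\) from Lemma~\ref{lem-normal}. For \(\nu\in[1,2]\),
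let \(G_1\) be the Gram matrix of \((\chi D_\nu)^*g\). Its condition number on
\(\Sigma\) is at most \(8\). There are therefore \(t_1\) and \(K_1\),
independent of \(g\) and \(\nu\), such that \(\ell'\ge1/K_1\), such that
\(\widehat PD_\nu(V_{t_1})\subset V_1\), and such that on \(V_{t_1}\)
\[
 \|G_1^{-1}\|\|G_1\|\le9,\qquad
 \|G_1^{-1}\|\|\nabla G_1\|\le K_1,\qquad
 \|d(\chi D_\nu)\|\le K_1.
\]
Apply Proposition~\ref{prop-fold} with this \(t_1\) and
\(\varepsilon=1/(2K_1)\). The resulting \(\iota,\ell,\lambda\) do not depend
on \(g\). Choose \(\nu\) so that \(\ell'/\nu\) is an integer multiple of
\(\lambda\ell\).

Apply Lemma~\ref{lem-interpolate} to \(Q(p)=P(\nu\lambda p)\). Choose \(t\),
independently of \(g\), so large that Proposition~\ref{prop-fold}(ii) applies
and that
\[
 \Pi=\widehat PD_{\nu\lambda}W^t
\]
maps \(V_{-T}\) into \(V_1\). With the corresponding \(\beta\), define
\[
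 \psi=\chi D_\nu\beta D_\lambda W^t,\qquad \sigma_g=\psi\sigma'\psi^{-1}.
\]

On \(V_0\) we have \(\psi=\chi D_\nu\iota\), which gives (i). The Gram matrix
of \(\psi^*g\) is \(G_2=A^{\mathsf T}(G_1\circ\iota)A\). Therefore
\[
 \|G_2^{-1}\|\,(\|G_2\|+\|\nabla G_2\|)
 \le 9C_0^2+18C_0^2+C_0^2K_1\varepsilon\le K.
\]
Its period \(\ell'/(\nu\lambda)\) is a multiple of \(\ell\ge1\). This proves
(ii).

We can write \(\psi=\beta_1\Pi\), with \(\beta_1\) controlled and supported in
\(V_1\). The map \(\Pi\) is \(\widehat Q\) composed with an element of the
flow of \(W\). Hence \(\Pi\sigma'\Pi^{-1}=\sigma\) outside \(V_1\), and (iii)
follows.

Finally, \(\psi^{-1}(V_0\setminus\psi(V_0))=\Pi^{-1}(V_0)\setminus V_0\) lies
between two fixed tubes and is preserved by \(\sigma'\). On this set,
\(d\psi\) and its inverse are uniformly bounded and \(\sigma'\) is controlled.
This gives (iv).
\end{proof}

\begin{theorem}[Bi-Lipschitz quarter turn]\label{thm-turn}
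There is a \(1\)-periodic homeomorphism \(\Phi\) of \(U\), locally
bi-Lipschitz for the Carnot--Carath\'eodory metric, which equals \(\sigma\)
outside \(V_1\).
\end{theorem}

\begin{proof}
Let \(g_0\) be the metric making \(E_1,E_2\) orthonormal, with period \(1\).
Apply Proposition~\ref{prop-step} repeatedly. We obtain maps \(\psi_j\) and
admissible metrics
\[
 g_j=e_j^*g_0,\qquad e_j=\psi_1\circ\dots\circ\psi_j,\qquad e_0=\Id.
\]
Put \(T_j=e_j(V_0)\) and \(\mathcal C=\bigcap_jT_j\). Then
\(T_{j+1}\subset\Int T_j\). Define
\[
 \Phi=\begin{cases}
 \sigma&\text{on }U\setminus T_0,\\
 e_j\circ\sigma_{g_j}\circ e_j^{-1}&\text{on }T_j\setminus T_{j+1},\\
 \Id&\text{on }\mathcal C.
 \end{cases}
\]
By (iii), adjacent formulas agree near their common boundary, and \(\Phi\)
preserves each \(T_j\setminus T_{j+1}\). Thus \(\Phi\) is a periodic bijection
which restricts to a contactomorphism of \(U\setminus\mathcal C\). By (i) and
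(iv), the maps \(\Phi^{\pm1}\) move points of \(T_j\) by a Euclidean distance
\(O(2^{-j})\). So \(\Phi\) is a homeomorphism.

Let \(a\in V_0\setminus\psi_{j+1}(V_0)\). The norm of the horizontal
differential of \(\Phi\) at \(e_j(a)\) equals that of \(\sigma_{g_j}\) at
\(a\), measured in \(g_j\). The points \(a\) and \(\sigma_{g_j}(a)\) are
joined in \(V_0\) by a path of bounded Euclidean length. By admissibility, the
Gram matrices of \(g_j\) at these two points are uniformly comparable to one
scalar matrix. By (iv), the horizontal differentials of \(\Phi^{\pm1}\) are
therefore bounded on \(V_0\setminus\mathcal C\) by a constant \(L\ge1\).

Consider a horizontal path in \(V_0\) from \(a\) to \(b\). If it avoids
\(\mathcal C\), its image is at most \(L\) times as long. Otherwise, apply
\(\Phi\) to the parts before its first point and after its last point in
\(\mathcal C\), and leave the middle part unchanged. Since \(\Phi\) is
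continuous and fixes \(\mathcal C\), this gives a horizontal path from
\(\Phi(a)\) to \(\Phi(b)\) which is at most \(L\) times as long. The same
argument applies to \(\Phi^{-1}\).
\end{proof}

\subsection{Proof of the bi-Lipschitz flexibility theorem}

Let \(J=\R^2\times\R\), with coordinates \((y,z,s)\) and contact form
\(\alpha_J=y\,ds+dz\). Its negative region is the half-plane \(\{y\le0\}\).
Embed \(U\) in \(J\) by
\[
 y=-e^q\cos x,\qquad z=-e^q\sin x,\qquad s=p-x.
\]
This map commutes with translations and pulls \(\alpha_J\) back to
\(-e^q\alpha\). It identifies \(V_0\) with \(\Delta\times\R\), where
\(\Delta\subset\R^2\setminus\{0\}\) is a disk around the left half of the unit
circle.

\begin{lemma}[Cutting the negative region]\label{lem-cut}
There is an invariant contact structure \(\xi'\) on \(J\), standard outside
\(\Delta\times\R\), whose negative region is obtained from \(\{y\le0\}\) by
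cutting along this half-circle. It consists of a closed disk and a closed
topological half-plane. There is a \(1\)-periodic locally bi-Lipschitz
homeomorphism \((J,\ker\alpha_J)\to(J,\xi')\) supported in
\(\Delta\times\R\).
\end{lemma}

\begin{proof}
Near \(\partial V_0\), the map \(\sigma\) has the form
\((b,s)\mapsto(\bar\sigma(b),s+k(b))\). Extend \(\bar\sigma\) to a
diffeomorphism of \(\Delta\), and \(k\) to a function on \(\Delta\). This
gives a diffeomorphism \(h\) of \(V_0\) which commutes with translations. On
\(V_0\), define \(\xi'\) by the form \(-h^*\alpha_J\). Near \(\partial V_0\)
this is a positive multiple of \(\alpha_J\). The required homeomorphism is
\(h^{-1}\Phi\), extended by the identity.

The line \(y=0\) meets \(\Delta\) in two arcs, corresponding to
\(x=\pm\pi/2\). They divide \(\Delta\) into a negative middle piece and two
positive end pieces. The middle piece connects the inner part of the
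half-plane to the outer part. For \(\xi'\), the negative region in \(\Delta\)
is the preimage of the two end pieces. It consists of two disjoint disks, one
attached to each negative arc of \(\partial\Delta\). So the inner and outer
parts are now disconnected.
\end{proof}

\begin{proposition}[Lutz twists]\label{prop-twist}
The solid torus \(\{r<r_0\}\times\R/\Z\), with the form \(dt+r^2d\varphi\), is
mapped to its Lutz twist by a compactly supported bi-Lipschitz homeomorphism.
\end{proposition}

\begin{proof}
Choose an integer \(k\) with \(2\pi kr_0^2>1\). Both structures are invariant
under the free circle action generated by
\(\partial_t-2\pi k\partial_\varphi\). Use \(s=t\) and the base coordinate
\(re^{i(\varphi+2\pi kt)}\). The original negative region is the outer annulus
\(\{1-2\pi kr^2\le0\}\). The twisted one is \(\{h_1-2\pi kh_2\le0\}\), which
consists of an outer annulus and a central disk.

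Write the original form as \(a\,ds+\mu\). Near a zero of \(a\), condition
\eqref{eq-invariant} lets us write \(\mu=b\,dz\) with \(b>0\), and shows that
\(y=a/b\) and \(z\) are coordinates. The form is then \(b\,\alpha_J\). After
centering and scaling \((y,z)\), we can apply Lemma~\ref{lem-cut} inside this
chart.

The new negative region consists of an outer annulus and a disjoint disk. A
compactly supported isotopy of the base takes it to the negative region of the
Lutz twist. Lemma~\ref{lem-lutz} and Gray's theorem finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-flex}]
By Proposition~\ref{prop-twist}, a Lutz twist does not change the bi-Lipschitz
type of a closed contact manifold. Twist \(\xi_0\) and \(\xi_1\) once each.
By (F1), finitely many further twists make the first structure homotopic to
the second. Both are overtwisted, so they are isotopic. A contactomorphism of
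closed manifolds is bi-Lipschitz.
\end{proof}

\subsection{Proof of the vertical axis theorem}

\begin{proof}[Proof of Theorem~\ref{thm-axis}]
With the horizontal metric \(dy^2+ds^2\), the space \(J\) is isometric to
\(\He\), and \(L=\{y=z=0\}\) is a horizontal line. We construct a map
\((\He,Z)\to(J,L)\).

Let \(\tau_s\) denote translation in the last coordinate of either space. It
is an isometry. For a large \(\rho\), let \(\delta\) denote the similarities
\[
 (b,t)\mapsto(\rho b,\rho^2t)\ \text{ of }\He,\qquad
 (y,z,s)\mapsto(\rho^2y,\rho^4z,\rho^2s)\ \text{ of }J.
\]
In both cases \(\delta\tau_s\delta^{-1}=\tau_{\rho^2s}\). Thus a single group
\(\mathcal G=\R\rtimes\Z\) acts properly and cocompactly on
\(\He\setminus Z\) and on \(J\setminus L\). We equip each invariant contact
structure with an invariant metric. For the standard structures we take the
standard length element divided by the distance to the axis.

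Perform a Lutz twist in a thin vertical tube around \(\{1\}\times\R\subset\He\),
and in all its images under powers of \(\delta\). We obtain a
\(\mathcal G\)-invariant structure \(\xi_1\) on \(\He\setminus Z\). Similarly,
apply Lemma~\ref{lem-cut} in all the tubes \(\delta^j(\Delta\times\R)\), which
are disjoint for large \(\rho\). We obtain a \(\mathcal G\)-invariant
structure \(\xi_2\) on \(J\setminus L\).

Proposition~\ref{prop-twist} and Lemma~\ref{lem-cut}, conjugated by powers of
\(\delta\), give homeomorphisms
\[
 f_1:(\He\setminus Z,\xi)\to(\He\setminus Z,\xi_1),\qquad
 f_2:(J\setminus L,\ker\alpha_J)\to(J\setminus L,\xi_2).
\]
Each consists of isometric copies of one periodic map. So each is bi-Lipschitz
and has bounded displacement in the invariant metrics.

For both \(\xi_1\) and \(\xi_2\), the base is a punctured plane and its
quotient by \(\delta\) is a torus. In both cases the negative region is the
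preimage of one closed disk in this torus. Hence there is a diffeomorphism of
the bases which commutes with \(\delta\) and matches the negative regions. We
can choose its orientation so that its product with the identity of \(\R\)
matches the contact orientations. Now apply Lemma~\ref{lem-lutz}. The Gray
vector field is \(\mathcal G\)-invariant, and is complete by cocompactness. We
obtain a \(\mathcal G\)-equivariant contactomorphism \(\Psi\) from \(\xi_1\)
to \(\xi_2\). It is bi-Lipschitz in the invariant metrics.

Define
\[
 f=f_2^{-1}\circ\Psi\circ f_1\ \text{ on }\He\setminus Z,\qquad
 f(0,t)=(0,0,t).
\]
The invariant metrics of the standard structures are conformal to the standard
metrics. Therefore \(H_f\) is bounded on \(\He\setminus Z\).

Write \(a\in\He\setminus Z\) as \(\tau_t\delta^j(b,0)\), with
\(1\le|b|\le\rho\). By equivariance and bounded displacement,
\(f(a)=\tau_t\delta^j(a')\), where \(a'\) lies in a fixed compact subset of
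\(J\setminus L\). Thus, for \(z=(0,t_0)\),
\[
 d(a,z)\asymp\rho^j+|t-t_0|^{1/2},\qquad
 d(f(a),f(z))\asymp\rho^{2j}+|t-t_0|.
\]
This proves \eqref{eq-square}, which is clear when \(a\in Z\). The estimate
shows that \(f\) and \(f^{-1}\) are continuous along the axes, and that
\(H_f\le C^2\) on \(Z\). Hence \(f\) is quasiconformal.
\end{proof}

\section{Small dilatation and sharpness}

\subsection{Barycentric approximation}

Let \(f\) be a homeomorphism of \(S^3\). Its Bergman barycentric extension
\(w=E(f)(z)\) is the unique solution in \(\B^2\) of
\begin{equation}\label{eq-bary}
 \int_{S^3}\frac{f(\zeta)}{1-\langle f(\zeta),w\rangle}
 \Bigl(\frac{1-|z|^2}{|1-\langle z,\zeta\rangle|^2}\Bigr)^2d\zeta
 -\frac w{1-|w|^2}=0.
\end{equation}
Here the product is Hermitian and \(d\zeta\) is normalized surface measure. By
\cite[Theorem~1.1 and Lemma~4.1]{KGJ}, the map \(E(f)\) is real-analytic, and
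\(E(AfB)=A\,E(f)\,B\) for holomorphic or anti-holomorphic automorphisms
\(A,B\). The next lemma is the normalization argument of \cite{KGJ}, adapted
to quasiconformal maps and higher derivatives.

\begin{lemma}[Normalized extensions]\label{lem-bary}
There is a closed ball \(O\) about \(0\) with the following property. For
every \(\varepsilon>0\) there is \(K_*>1\) such that, for every
\(K_*\)-quasiconformal \(f\) and every isometry \(B\) of \(\B^2\), some
isometry \(A\) satisfies
\[
 \|AfB-\Id\|_{C^0(S^3)}<\varepsilon,\qquad
 \|E(AfB)-\Id\|_{C^3(O)}<\varepsilon.
\]
\end{lemma}

\begin{proof}
Choose \(A\) so that \(g=AfB\) satisfies \(E(g)(0)=0\). Then
\(\int g\,d\zeta=0\), which excludes constant limits in (F2). So, for \(K_*\)
close to one, \(g\) is uniformly close to an isometry fixing \(0\). We absorb
this isometry into \(A\).

As \(g\to\Id\) uniformly, the left side of \eqref{eq-bary} converges with all
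derivatives on compact subsets of \(\B^2\times\B^2\). For \(g=\Id\), its
\(w\)-derivative at \((0,0)\) is \(-I\). The implicit function theorem gives
the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-small}]
By Lemma~\ref{lem-bary}, the differential of \(E(f)\) is invertible
everywhere. It therefore induces a smooth self-map \(\mathcal F\) of the unit
tangent bundle \(T^1\B^2\), which we equip with an invariant metric. Let
\(e:T^1\B^2\to S^3\) send a vector to the endpoint of its geodesic ray.

For \(r\ge1\), let \(S_r\subset T^1\B^2\) consist of the outward unit normals
to the geodesic sphere of radius \(r\) about \(0\). Then \(e_r=e|_{S_r}\) is a
diffeomorphism. Fix \(v_0\in T^1_0\B^2\). For \(v\in S_r\), choose an isometry
\(B\) taking \(v_0\) to \(v\). Near \(v_0\), the submanifolds \(B^{-1}S_r\)
form a relatively compact family in the smooth topology. Their limit as
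\(r\to\infty\) is the outward normal bundle of a horosphere, on which \(e\) is
also a local diffeomorphism.

By Lemma~\ref{lem-bary}, the map \(A\mathcal FB\) is \(C^2\)-close to the
identity near \(v_0\). Hence, for a sufficiently small \(\varepsilon\)
independent of \(r\), the map \(e\circ\mathcal F:S_r\to S^3\) is a local
diffeomorphism. It is a diffeomorphism because \(S^3\) is simply connected.
Moreover, the pullbacks of the standard contact structure by \(e_r\) and by
\(e\circ\mathcal F\) are defined by unit one-forms on \(S_r\) which are
\(C^1\)-close, uniformly in \(r\).

The convex combinations of these forms are contact, and their Gray vector
field is uniformly small. Its time-one map \(k_r\) has small displacement, and
\[
 \phi_r=e\circ\mathcal F\circ k_r\circ e_r^{-1}
\]
is a smooth contactomorphism of \(S^3\).

It remains to prove convergence. With \(v,A,B\) as above,
\[
 B^{-1}f^{-1}\phi_r(e(v))
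 =(AfB)^{-1}\bigl(e\bigl((A\mathcal FB)(B^{-1}k_r(v))\bigr)\bigr).
\]
This point lies in a fixed closed neighborhood \(\Omega\) of \(e(v_0)\) which
omits \(e(-v_0)\). As \(r\to\infty\), the diameter of \(B(\Omega)\) tends to
zero, uniformly in \(v\). Since \(B(\Omega)\) contains \(e(v)\), we conclude
that \(f^{-1}\phi_r\to\Id\) uniformly.
\end{proof}

\subsection{Failure of approximation and factorization}

\begin{proof}[Proof of Corollary~\ref{cor-factor}]
The homeomorphisms of \(S^3\) which are uniform limits of contactomorphisms
form a group. By Theorem~\ref{thm-small}, it contains all finite compositions
of \(K_*\)-quasiconformal maps.

Extend the map \(f\) of Theorem~\ref{thm-axis} to \(S^3\). The closure of a
horizontal line is a Legendrian circle, and the closure of \(Z\) is a smooth
transverse circle. The map \(f^{-1}\) takes the first to the second. By (F3),
it does not belong to the group, and so neither does \(f\).
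\end{proof}

\subsection*{Concluding remarks}

The flows of Kor\'anyi and Reimann \cite{KR} are a principal source of
quasiconformal maps of \(\He\). Subdividing the time interval factors such a
flow into maps of small dilatation. The map of Theorem~\ref{thm-axis}
therefore cannot be obtained from these flows.

Our construction is three-dimensional and gives no useful numerical value for
the dilatation. We do not know whether Theorem~\ref{thm-flex} has an analogue
in higher dimensions.

\end{document}
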